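\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\bA{\mathbb A} \def\bC{\mathbb C} \def\bP{\mathbb P}
\def\bQ{\mathbb Q} \def\bR{\mathbb R} \def\bZ{\mathbb Z}
\def\bx{\mathbf x}
\def\cB{\mathcal B} \def\cE{\mathcal E} \def\cO{\mathcal O} \def\cQ{\mathcal Q}
\def\GL{\mathrm{GL}} \def\SL{\mathrm{SL}} \def\Gr{\mathrm{Gr}}
\def\Sym{\mathrm{Sym}} \def\Hess{\mathrm{Hess}}
\def\ord{\mathrm{ord}} \def\dv{\mathrm{div}}

\begin{document}

\title{Enumerative Galois theory for the twenty-seven lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R32 (primary); 11G35, 14E30, 14J26 (secondary)}
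\keywords{Galois theory, cubic surfaces, Fujita invariant}

\begin{abstract}
We show that there are $cH^{16} + O_\varepsilon(H^{15+\varepsilon})$ smooth, quaternary cubic forms with integer coefficients in $[-H,H]$ for which the Galois group of the 27 lines is smaller than $W(E_6)$, and that all but $O_\varepsilon(H^{15+\varepsilon})$ of them vanish on a rational line. The constant $c$ is explicit and the exponent 15 is optimal. This settles van der Waerden's problem for cubic surfaces, in the strongest form conjectured by O'Dorney. The proof uses the recent uniform Bombieri--Lang theorem of Alp\"oge et al.
\end{abstract}
\maketitle

\section{Introduction}

Consider cubic forms $F(x,y,z,w)$ with integer coefficients, and write $|F|$ for the largest absolute value of the twenty coefficients. We call $F$ \emph{smooth} if the surface $S_F \subset \bP^3$ that it defines is smooth. In this case $S_F$ contains 27 lines over $\overline \bQ$, and the \emph{Galois group} $G_F$ of their field of definition preserves their incidences. It is therefore a subgroup, defined up to conjugacy, of the Weyl group $W = W(E_6)$. The generic cubic surface has Galois group $W$, see \cite{Har1979}, so Hilbert's irreducibility theorem gives $G_F = W$ for almost all $F$. We shall count the exceptions.

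\subsection{O'Dorney's conjecture}

For polynomials in one variable, van der Waerden \cite{vdW1936} predicted that most failures of the Galois group to be full are caused by reducibility. Bhargava \cite{Bha2025} determined the order of magnitude of the number of failures, and later developments are described in \cite{BP2026}. O'Dorney \cite{OD2026} posed the corresponding problem for cubic surfaces, which is to estimate
\[
E(H) := \# \{ F \text{ smooth}: |F| \le H, \ G_F \ne W \}.
\]
A rational line on $S_F$ forces $G_F \ne W$, and to contain a given line is to satisfy four linear conditions. This gives the first of O'Dorney's inequalities
\[
H^{16} \ll E(H) \ll_\eps H^{19 + \frac1{21} + \eps}.
\]
The second rests on estimates for thin sets due to Bonolis, Pierce and Woo \cite{BPW2025}, and to Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV2025}. O'Dorney made three conjectures of increasing strength. The first two are that $E(H) \ll H^{19}$ and that $E(H) = H^{16+o(1)}$. To state the third, let $R(H)$ count the smooth $F$ with $|F| \le H$ that vanish on a rational line.

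\begin{conj}[O'Dorney]
There exists $c > 0$ such that $E(H) \sim R(H) \sim cH^{16}$.
\end{conj}

\noindent Even the asymptotic formula for $R(H)$ is left open in \cite{OD2026}. We prove the conjecture, with a power saving. For a rational line $\ell \subset \bP^3$, let $\Lambda_\ell \subset \bZ^{20}$ be the rank 16 lattice of cubic forms vanishing on $\ell$, and put
\[
c = \sum_\ell c_\ell, \qquad c_\ell = \frac{\mathrm{vol}_{16}( \bR \Lambda_\ell \cap [-1,1]^{20})}{\det \Lambda_\ell}.
\]

\begin{thm} \label{MainThm}
The series defining $c$ converges, and for any $\eps > 0$ we have
\[
E(H) = cH^{16} + O_\eps(H^{15+\eps}), \qquad R(H) = cH^{16} + O_\eps(H^{15+\eps}).
\]
\end{thm}

\noindent The exponent 15 cannot be lowered, since the forms vanishing on the line $z=w=0$ already make both counting functions jump by $\gg H^{15}$ at each large integer.

The same formula counts the smooth cubic surfaces whose Picard rank over $\bQ$ exceeds one, as their number lies between $R(H)$ and $E(H)$. A surface with $G_F = W$ has only constant Brauer classes \cite{PV2004}, so it also follows that just $O_\eps(H^{15+\eps})$ of our surfaces have a Brauer--Manin obstruction to the Hasse principle.

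\subsection{The six maximal subgroups}

For $M \le W$, let $N_M(H)$ count the smooth $F$ with $|F| \le H$ for which $G_F$ is conjugate to a subgroup of $M$.

\begin{thm} \label{Groups}
If $M$ is a maximal subgroup of $W$, and is not the stabiliser of a line, then
\[
N_M(H) \ll_\eps H^{15+\eps}.
\]
\end{thm}

\noindent When $M$ has index two, this counts the surfaces whose suitably normalised discriminant is a non-zero square \cite{EJ2012}. The exponent in \cite{OD2026} is $19 + \frac1{21} + \eps$ in that case, and 19 in the others.

Let $V = \bA^{20}$ be the space of cubic forms, and let $U \subset V$ be the smooth locus. Marking the lines gives a geometrically irreducible, \'etale Galois cover $\tilde U \to U$ with group $W$. Put $U_M = \tilde U/M$. Then $G_F$ is conjugate to a subgroup of $M$ if and only if $F$ lifts to a rational point of $U_M$. The group $\GL_4$ acts on $U_M$ by changes of variables, and a subvariety is \emph{invariant} if it is closed, irreducible, and stable under this action.

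If an irreducible variety $Y$ maps generically finitely onto its image in $\bP(V) = \bP^{19}$, then its \emph{Fujita invariant} is
\[
a(Y) = \inf \{ t : K + tL \text{ is pseudo-effective} \}.
\]
Here $K$ and $L$ are the canonical and hyperplane classes on a smooth projective model of $Y$ mapping to $\bP^{19}$. For an invariant subvariety $Y \subseteq U_M$, we write $a(Y)$ for the Fujita invariant of the quotient of $Y$ by scalars. According to Batyrev and Manin \cite{BM1990}, this number should govern the growth of rational points. Our main geometric result is the following.

\begin{thm} \label{Geometric}
Let $M$ be a maximal subgroup of $W$, and let $Y \subseteq U_M$ be an invariant subvariety over $\bC$. Then $a(Y) \le 15$, unless $M$ is the stabiliser of a line and $Y = U_M$.
\end{thm}

There are six conjugacy classes of maximal subgroups \cite{Atlas, Dol2012}. We list them below, along with the upper bounds that we obtain for $a(Y)$ in codimensions zero and one.

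\begin{center}
\begin{tabular}{|c|l|c|c|}
\hline
Index & $M$ & Codim.\ 0 & Codim.\ 1 \\
\hline
2 & kernel of the determinant & 28/3 & 37/3 \\
27 & stabiliser of a line & 16 & 15 \\
36 & stabiliser of a pair of roots $\pm \alpha_0$ & 12 & 15 \\
40 & stabiliser of a subsystem of type $3A_2$ & 12 & 15 \\
40 & normaliser of a group of order 3 & 28/3 & 37/3 \\
 & fixing no non-zero vector of $E_6$ & & \\
45 & stabiliser of a tritangent plane & 13 & 14 \\
\hline
\end{tabular}
\end{center}

\subsection{Slicing, symmetry, and vector fields}

The deep arithmetic input is the uniform Bombieri--Lang theorem of Alp\"oge et al.\ \cite{Alp2026}, whose proof is at present available as a Lean formalisation. We use it as a black box, through Theorem \ref{UBL} below. Theorems \ref{MainThm} and \ref{Groups} depend on it, whereas Theorem \ref{Geometric} does not. Ben-Porath \cite{BP2026} showed how to turn it into a bound for the number of points outside a proper closed subset, by slicing and by introducing auxiliary variables, and we follow him in this.

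Nothing is known about the closed subset that arises, so one has to be prepared for any subvariety. We use the action of $\GL_4$ to reduce to invariant subvarieties. In codimension at least two we study these by the minimal model program, in the spirit of \cite{LTT2018}. The point is that $\SL_4$ cannot act non-trivially on a curve or a surface. A smallest counterexample to Theorem \ref{Geometric} must therefore be a Fano variety of very large index, and its linear and quadratic forms then fail to fit together as representations.

In codimension at most one we construct differential forms. As in \cite{BP2026}, we obtain forms on subvarieties by contracting a volume form with vector fields. For four of the six groups, our vector fields come from an 1899 formula of Nanson \cite{Nan1899} for the discriminant. The resulting forms have poles, which we bound by analysing the singularities of the discriminant, and then cancel using Coble's irrational invariants \cite{Cob1917}.

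Finally, the surfaces with a rational line of large height need separate treatment, as the relevant Fujita invariant is 16. Such a line makes a large square divide the discriminant. The cofactor is then unusually small, and we obtain a saving by adjoining it as an extra coordinate.

\subsection*{Organisation}
In \S \ref{Counting} we deduce Theorem \ref{Groups} from Theorem \ref{Geometric}. The latter is proved in codimension at least two in \S \ref{Small}, and in the remaining cases in \S \ref{Large}, after a study of the discriminant in \S \ref{Disc}. We count rational lines in \S \ref{Lines}, which finishes the proof of Theorem \ref{MainThm}.

\subsection*{Notation}
The parameter $H$ is large, and implied constants may depend on $\eps$ and on any fixed geometric data. Geometric arguments take place over $\bC$, and divisor classes have rational coefficients. We write $\bP(\cE)$ for the bundle of lines in $\cE$. The discriminant $\Delta$ is an irreducible polynomial of degree 32 on $V$, and
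\begin{equation} \label{Covariance}
\Delta(F \circ g) = (\det g)^{24} \Delta(F) \qquad (g \in \GL_4).
\end{equation}
A cubic form is a \emph{cone} if it involves at most three variables after a linear substitution.

\section{From differential forms to point counts}
\label{Counting}

Our goal in this section is to show that Theorem \ref{Geometric} implies Theorem \ref{Groups}.

Let $Y$ be an irreducible complex variety. A \emph{volume form} on $Y$ is a formal $m$th root $\omega$ of a non-zero rational $m$-canonical form, and is \emph{single-valued} if one can take $m=1$. Volume forms may be multiplied by rational powers of non-zero rational functions. A \emph{valuation} will mean the order of vanishing $v$ along a prime divisor on a smooth birational model of $Y$. We put
\[
A_v(\omega) = 1 + \ord_v(\omega),
\]
which is an integer if $\omega$ is single-valued. For a tuple $\bx$ of functions we put $v(\bx) = \min_i v(x_i)$. In particular, the quantity $v(F)$ is the least valuation of a coefficient of $F$. Regular differential forms pull back to regular forms, and logarithmic forms to logarithmic forms, which gives the following standard fact.

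\begin{lemma} \label{Pullback}
Let $\eta$ be a differential form on a smooth variety $P$, with at worst logarithmic poles along a simple normal crossing divisor $D$. Suppose that $Y \dashrightarrow P$ has image not contained in $D$, and that $\eta$ pulls back to a volume form $\omega$ on $Y$. If $v$ has a centre on $P$ then $A_v(\omega) \ge 0$, and if this centre is not contained in $D$ then $A_v(\omega) \ge 1$.
\end{lemma}

\subsection{Slicing}

The uniform Bombieri--Lang theorem covers the rational points of a variety of bounded degree, in an affine space of bounded dimension, by boundedly many points and subvarieties of bounded degree that are not of general type \cite[Theorem 2.16]{BP2026}. We need only the following consequence, which is \cite[Proposition 3.6]{BP2026}, applied to an affine embedding whose coordinates include those of $\psi$.

\begin{thm}[Alp\"oge et al., Ben-Porath] \label{UBL}
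Let $Y$ be a geometrically irreducible affine variety over $\bQ$, and let $\psi: Y \to \bA^k$ be a dominant morphism, where $1 \le k < \dim Y$. Suppose that the geometric generic fibre is irreducible and of general type. Then there is a proper closed subset $Z \subset Y$ such that $\psi^{-1}(b)$ has $O(1)$ rational points outside $Z$, uniformly for $b \in \bZ^k$.
\end{thm}

The next argument is Ben-Porath's \cite[\S 1]{BP2026}. We give the details in the generality that we require.

\begin{prop} \label{Count}
Let $Y$ be a geometrically irreducible variety over $\bQ$, and let $\bx: Y \to \bA^s$ be a morphism that is generically finite onto its image. Let $\theta > 0$ be rational, and suppose that some volume form $\omega$ on $Y_\bC$ satisfies
\begin{equation} \label{Hyp}
A_v(\omega) \ge
\begin{cases}
1, & \text{if } v(\bx) \ge 0 \\
\theta v(\bx), & \text{if } v(\bx) < 0
\end{cases}
\end{equation}
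for all valuations $v$. Then for each $\eps > 0$ there is a proper closed subset $Z \subset Y$ such that
\[
\# \{ P \in Y(\bQ) \setminus Z: \bx(P) \in (\bZ \cap [-T,T])^s \} \ll T^{\theta + \eps} \qquad (T \ge 1).
\]
\end{prop}

\begin{proof}
We may assume that $Y$ is affine. Put $k = \lceil \theta \rceil + 2$, let $d$ be a large integer, and let $n$ be the greatest integer for which
\[
\theta' := \theta + (n+1)/d < k.
\]
Then $n \ge d > k$. On $Y^+ = Y \times \bA^n$, consider
\[
\bx^+ = (\bx, u_1^d, \ldots, u_n^d), \qquad \omega^+ = \omega \wedge du_1 \wedge \cdots \wedge du_n.
\]
Given a valuation $v$ on $Y^+$, put $e = \max\{0, -v(\bx^+)\}$. We claim that
\begin{equation} \label{Claim}
\ord_v(\omega^+) \ge -\theta' e.
\end{equation}

Choose a smooth projective model $Y_1$ of $Y$ on which $\bx$ extends to a morphism to $\bP^s$, such that the pullback $D$ of the hyperplane at infinity has simple normal crossing support. By \eqref{Hyp}, the form $\omega$ is regular away from $D$, and is logarithmic after twisting by $\theta D$. The form $du$ on $\bP^1$ is logarithmic after twisting by the point at infinity. Apply Lemma \ref{Pullback} to local generators of the logarithmic canonical bundle of $Y_1 \times (\bP^1)^n$. This gives \eqref{Claim} when $e=0$, and in general it gives
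\[
\ord_v(\omega^+) \ge -1 - \theta e + \sum_{i \le n} \min \{0, v(u_i) \}.
\]
Each summand is at least $-e/d$. If some $u_i$ has a pole then $1 \le e/d$, and \eqref{Claim} follows. If none has a pole and $e \ge 1$, then the right hand side is at least $-(\theta+1)e \ge -\theta' e$. This proves the claim.

Pass to a smooth projective model of $Y^+$ on which $\bx^+$ extends to a morphism to projective space, with hyperplane class $L^+$. The class $L^+$ is big, and $K + \theta' L^+$ is effective by \eqref{Claim}, so $K + kL^+$ is big. By Bertini's theorem and adjunction, the intersection of $k$ general hyperplane sections is irreducible and of general type. Theorem \ref{UBL} therefore applies to a map $\psi$ given by $k$ sufficiently general integral linear forms in $\bx^+$. Thus, outside a proper closed subset $Z^+$, there are $O(T^k)$ rational points at which $\bx^+$ is integral and bounded by $T$.

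Let $Z$ be the set of $P \in Y$ for which $\{P\} \times \bA^n \subseteq Z^+$. Over any other point, the fibre of $Z^+$ lies in a hypersurface of bounded degree. For large $T$, it therefore misses $\gg T^{n/d}$ integer vectors with $|u_i| \le T^{1/d}$. The count in question is consequently $O(T^{k - n/d})$, and $k - n/d \le \theta + 2/d$.
\end{proof}

\begin{lemma} \label{Dictionary}
Let $Y \subseteq U_M$ be an invariant subvariety, and let $\theta \ge 1$ be rational.
\begin{enumerate}
\item If $a(Y) < \theta$, then some volume form on $Y$ satisfies \eqref{Hyp} with $\bx = F$.
\item If a volume form $\omega$ on $Y$ is homogeneous of degree $\theta$ under scaling of $F$, and $A_v(\omega) \ge 1$ whenever $v(F) = 0$, then $a(Y) \le \theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0$ be a smooth projective model of the quotient by scalars, mapping to $\bP^{19}$. Over the open set where a coefficient $f$ of $F$ generates $L$, a homogeneous volume form of degree $\theta$ can be written as $f^\theta \eta \wedge df/f$, with $\eta$ a volume form on $Y_0$. This identifies such forms with roots of rational sections of multiples of $K + \theta L$. A prime divisor of $Y_0$ gives a valuation on $Y$ with $v(F) = 0$, so in (2) the section is regular. In (1), choose a regular section. Given $v$, take $f$ with $v(f) = v(F)$. Lemma \ref{Pullback} on $Y_0 \times \bP^1$ shows that $A_v(\omega) \ge \theta v(F)$, and that $A_v(\omega) \ge 1$ if $v(F) = 0$.
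\end{proof}

\subsection{The smallest exceptional set}
\label{Smallest}

We can now deduce Theorem \ref{Groups}. Fix $\eps$, and call a closed subset $Z \subseteq U_M$, defined over $\bQ$, \emph{admissible} if $U_M \setminus Z$ has $O(H^{15+\eps})$ rational points lying over integral forms with $|F| \le H$. The whole of $U_M$ is admissible, and so is the intersection of two admissible sets. As $U_M$ is noetherian, there is a unique smallest admissible set $Z_0$.

A non-singular integer matrix $g$ acts injectively on $U_M(\bQ)$, preserves integrality, and changes $|F|$ by a bounded factor. Hence $g^{-1}Z_0$ is admissible, and $gZ_0 \subseteq Z_0$. These matrices are Zariski dense in the connected group $\GL_4$, so each irreducible component $Y$ of $Z_0$ is invariant. By minimality $Y(\bQ)$ is dense in $Y$, so $Y$ is geometrically irreducible.

Theorem \ref{Geometric} gives $a(Y) \le 15$. By Lemma \ref{Dictionary} and Proposition \ref{Count}, we can then replace $Y$ by a proper closed subset without losing admissibility. This contradicts minimality, so $Z_0$ is empty, as required.

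\section{Small subvarieties}
\label{Small}

We turn to Theorem \ref{Geometric}. Recall that $a(Y) \le \dim Y + 1$, see \cite{LTT2018}. By the ramification formula, the Fujita invariant of $Y$ is at most that of its image in $\bP^{19}$. The case of codimension at least two therefore follows from the proposition below, in which Galois groups play no part.

\begin{prop} \label{SmallProp}
Let $Y \subset \bP^{19}$ be closed, irreducible and $\SL_4$-stable, of dimension $r \le 17$. Then $a(Y) \le 15$.
\end{prop}

Assume for a contradiction that $Y$ is a counterexample with $r$ minimal, and note that $r \ge 15$. We use standard facts about the minimal model program from \cite{KM1998}.

\subsection{Reduction to a Fano variety}

Take an equivariant resolution of $Y$, and run the minimal model program over $Y$, using \cite{BCHM2010}. This produces a birational morphism $X \to Y$, where $X$ is projective, $\bQ$-factorial and terminal, and $K_X$ is nef over $Y$. As $\SL_4$ is connected, all extremal contractions and flips are equivariant.

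The class $K_X + 15L$ is not pseudo-effective, and so it is not nef. Since $L$ is nef, the cone theorem provides a $K_X$-negative extremal ray on which $K_X + 15L$ is negative. The class $L$ is positive on this ray, because $K_X$ is nef over $Y$. Thus $K_X + \lambda L$ vanishes on the ray for some rational $\lambda > 15$. Let $\varphi: X \to B$ be its contraction.

Suppose first that $\varphi$ is birational. Andreatta and Tasin \cite[Theorem 1.1]{AT2014} proved that a birational extremal contraction of a projective, $\bQ$-factorial, terminal $r$-fold is a weighted blow-up of a smooth point, if $K_X + (r-2)L'$ is negative on the ray for some ample Cartier divisor $L'$. We apply this with $L'$ the sum of $L$ and the pullback of a sufficiently ample divisor on $B$. Hence $\varphi$ contracts an $\SL_4$-stable prime divisor $\Phi$ to a point. On $\Phi$ the class $L$ is ample, and $K_X + \Phi \equiv -\lambda' L$ for some $\lambda' > \lambda$. On the normalisation $\Phi^\nu$, the class $K_X + \Phi$ is the sum of $K_{\Phi^\nu}$ and an effective divisor \cite[\S 4.1]{Kol2013}. Therefore
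\[
(K_{\Phi^\nu} + \lambda L) \cdot L^{r-2} < 0.
\]
Now $a(\Phi) > 15$, and the image of $\Phi$ is a smaller counterexample.

So $\varphi$ is a fibration. A general fibre $\Phi$ has $K_\Phi \equiv -\lambda L$, whence $a(\Phi) > 15$. It follows that $\dim \Phi \ge 15$ and $\dim B \le 2$. A proper closed subgroup of $\SL_4$ has codimension at least three, so the action on $B$ is trivial, and $\Phi$ is $\SL_4$-stable. By minimality, the base $B$ is a point. We conclude that $X$ has Picard number one, that $L$ is ample, and that
\[
-K_X \equiv \lambda L, \qquad \lambda > 15.
\]

The representation $V^*$ is irreducible, so it embeds into $H^0(X,L)$ as a base point free subspace of dimension 20. Terminal varieties are smooth in codimension two, so $r-2$ general members of $V^*$ cut out a smooth surface $S$ in the smooth locus of $X$. It is a del Pezzo surface, with
\begin{equation} \label{dP}
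-K_S \equiv (\lambda - r + 2)L.
\end{equation}

For any Weil divisor $D$ on $X$, the sheaf $\cO_X(D)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM1998}, and at least one of $D - K_X$ and $-D$ is ample. Kawamata--Viehweg vanishing and Serre duality thus give $H^i(X,D) = 0$ for $0 < i < r$. By the Koszul complex, the restriction $H^0(X,D) \to H^0(S,D)$ is surjective, and
\begin{equation} \label{Hilbert}
\sum_{k \ge 0} h^0(X,kL) t^k = (1-t)^{2-r} \sum_{k \ge 0} h^0(S,kL) t^k.
\end{equation}

\subsection{Fractional index}

Suppose that $\lambda \notin \bZ$. The Weil divisors
\[
D = K_X + \lceil \lambda \rceil L, \qquad D' = L - D
\]
are then both ample. Let $\Sigma \subseteq H^0(X,L)$ be the image of $H^0(X,D) \otimes H^0(X,D')$.

We claim that the corresponding multiplication map on $S$ has cokernel of dimension at most two. The restrictions of $D$ and $D'$ are positive multiples of the primitive class proportional to $-K_S$. If $K_S^2 \ge 3$ then the section ring of that class is generated in degree one \cite[\S 8.3]{Dol2012}, so the map is surjective. If $K_S^2 \le 2$ then $K_S$ is primitive, so $\lambda - r + 2 = 1/k$ for some integer $k \ge 2$, and $D'|_S = -K_S$. Two general anticanonical sections cut out a finite scheme of length $K_S^2$. Multiples of $K_S$ have no first cohomology, so by the Koszul complex the image contains every section of $L$ vanishing on this scheme. The claim follows.

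Restriction from $H^0(X,L)$ to $S$ has a kernel of dimension $r-2$, so $\Sigma$ has codimension at most $r < 20$. Hence $\Sigma$ meets $V^*$, and being a subrepresentation it contains $V^*$. At each point of $X$, therefore, some product of a section of $D$ and a section of $D'$ generates $L$. This forces $D$ and $D'$ to be Cartier.

One of them, say $D''$, is numerically equivalent to $\kappa L$ with $0 < \kappa \le 1/2$. By vanishing, we have $\chi(X, -kD'') = 0$ for $1 \le k \le 30$. This is absurd, since the Euler characteristic is a polynomial in $k$ of degree $r \le 17$.

\subsection{Integral index}

Suppose instead that $\lambda \in \bZ$. As $h^0(X,L) \ge 20$, we see from \eqref{Hilbert} that $h^0(S,L) \ge 5$. If $\lambda - r + 2 \ge 2$ then $S$ is a plane or a quadric, with $h^0(S,L) \le 4$. Thus $r = 17$, $\lambda = 16$ and $L|_S = -K_S$. With $d = K_S^2 \le 9$, Riemann--Roch and \eqref{Hilbert} give
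\[
h^0(X,L) = 16 + d, \qquad h^0(X,2L) = 136 + 18d.
\]

The representation $\Sym^2 V^*$ has two irreducible summands, of dimensions 84 and 126. The first is spanned by the quadrics $F \mapsto F(P)^2$, which have no common zero, and the second cuts out the threefold of cubes of linear forms. Neither vanishes on $Y$, so $h^0(X,2L) \ge 210$, and $d \ge 5$.

Write $H^0(X,L) = V^* \oplus V'$, so that $1 \le \dim V' \le 5$. The centre of $\SL_4$ acts trivially on $X$, so it acts on $V'$ by the same faithful character as on $V^* = \Sym^3 \bC^4$. The only possibility is that $V' = (\bC^4)^*$. Then $d = 8$ and $h^0(X,2L) = 280$.

A product of highest weight vectors is non-zero, as $X$ is irreducible. Hence $H^0(X,2L)$ contains the top summands of $V^* \otimes V'$ and $V' \otimes V'$, which have dimensions 70 and 10. Now
\[
280 \ge 84 + 126 + 70 + 10 = 290.
\]
This contradiction completes the proof of Proposition \ref{SmallProp}.

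\section{The singularities of the discriminant}
\label{Disc}

The following estimate will control the poles of our volume forms.

\begin{prop} \label{Integrable}
If $0 < \kappa < 1/2$ then $|\Delta|^{-2\kappa}$ is locally integrable on $V(\bC)$. If $\kappa = 1/2$ then it is locally integrable away from the cones.
\end{prop}

Fix $\kappa \in (0,1/2]$, and let $\cB$ be the set of forms near which $|\Delta|^{-2\kappa}$ is not integrable. This set is closed and $\GL_4$-stable.

\subsection{Rational double points}

Suppose that $S_F$ has only rational double points. Their Tjurina numbers sum to at most six, so the family $V$ is simultaneously versal for them \cite{dPW2000}. By \cite{Bri1971}, the product of their deformation spaces is the quotient of a vector space by a finite reflection group, and its discriminant pulls back to the square of the Jacobian of the quotient map. The reciprocal of the absolute value of this discriminant is therefore locally integrable. Near $F$, the polynomial $\Delta$ is a unit times its pullback under a submersion, so $F \notin \cB$.

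\subsection{A scaling argument}

Assign integer weights $\mathbf u = (u_1, \ldots, u_4)$ to the variables, and suppose that $F_0$ is weighted homogeneous of degree $e$. Let $N \subseteq V$ be a graded subspace such that $N + \mathfrak{gl}_4 F_0 = V$. The action map $\GL_4 \times (F_0 + N) \to V$ is a submersion at $(1,F_0)$. By \eqref{Covariance}, we may therefore test integrability at points near $F_0$ on the slice $F_0 + N$.

Give weight $e-i$ to the coordinates on the degree $i$ part of $N$, and let $s$ be the sum of these weights. By \eqref{Covariance}, the restriction of $\Delta$ to the slice is weighted homogeneous of degree
\[
d = 32e - 24(u_1 + \cdots + u_4).
\]

\begin{lemma} \label{Scaling}
Suppose that $s > \kappa d$, and that near $F_0$ the coordinates of positive weight vanish on $\cB \cap (F_0 + N)$. Suppose also that there is at least one such coordinate. Then $F_0 \notin \cB$.
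\end{lemma}

\begin{proof}
Up to a null set, a small polydisc in $N$ is a union of shells $\Omega_0, \Omega_1, \ldots$, where on $\Omega_k$ the weighted size of the coordinates of positive weight is $2^{-k}$ times that on $\Omega_0$. The integral over $\Omega_0$ is finite, by compactness. Weighted scaling by $2^k$ does not increase the remaining coordinates, so it maps $\Omega_k$ into $\Omega_0$. The integral over $\Omega_k$ is thus $O(4^{-k(s - \kappa d)})$, which is summable.
\end{proof}

\subsection{The remaining surfaces}

By the classification of cubic surfaces \cite{BW1979}, a form that is not a cone, and has worse than rational double points, is equivalent either to $x(x^2+y^2+zw)$ or to one of the four forms below. For each of the four we take $N$ to be a graded complement of $\mathfrak{gl}_4 F_0$, the cubic part of the Jacobian ideal.

\begin{center}
\begin{tabular}{|c|c|l|c|c|}
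\hline
$F_0$ & $\mathbf u$ & Basis for $N$ & $s$ & $d$ \\
\hline
$x^2z + y^2w$ & $(1,1,0,0)$ & $xw^2, yz^2, z^3, z^2w, zw^2, w^3$ & 10 & 16 \\
$x^2w + xyz + y^3$ & $(3,2,1,0)$ & $yz^2, yzw, yw^2, z^3, z^2w, zw^2, w^3$ & 27 & 48 \\
$x(y^2+zw)$ & $(1,0,0,0)$ & $x^3, yz^2, yzw, yw^2, z^3, z^2w, zw^2, w^3$ & 5 & 8 \\
$x(xw+yz)$ & $(2,1,1,0)$ & $y^3, z^3, y^2w, yzw, z^2w, yw^2, zw^2, w^3$ & 18 & 32 \\
\hline
\end{tabular}
\end{center}

\medskip

In every row $s > d/2$. These orbits have codimensions $6,7,8,8$, and the orbit of $x(x^2+y^2+zw)$ has codimension 7. Each orbit meets its own slice in an isolated point, and only orbits of larger dimension can accumulate on it. Lemma \ref{Scaling} therefore excludes the first row from $\cB$, and then the second.

Near the third form, the set $\cB$ now consists of reducible forms. These constitute a smooth variety there, with tangent space $\mathfrak{gl}_4 F_0 \oplus \bC x^3$, so locally they meet the slice in the line $F_0 + \bC x^3$. The coordinate on this line has weight $-2$, so Lemma \ref{Scaling} applies. As $\cB$ is closed, this excludes the orbit of $x(x^2+y^2+zw)$ as well. The fourth row then follows in the same way as the first two. Hence $\cB$ consists of cones.

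Finally, let $\kappa < 1/2$. For $k = 3,2,1,0$ in turn, we exclude the forms $F_0(x_1, \ldots, x_k)$ that need exactly $k$ variables. Give these variables weight 1 and the others weight 0, and take $e=3$. Let $N$ be a graded complement to the span of the $k(4-k)$ independent forms $x_j \partial F_0/\partial x_i$ with $i \le k < j$. The forms needing exactly $k$ variables constitute a smooth variety, whose tangent space is the sum of this span and the space of cubics in $x_1, \ldots, x_k$. Locally it meets the slice only in cubics in $x_1, \ldots, x_k$, on which the coordinates of positive weight vanish. Moreover
\[
s = (15-k)(4-k) \ge 12(4-k) = d/2.
\]
Lemma \ref{Scaling} applies once more, and Proposition \ref{Integrable} is proved.

\section{Large subvarieties}
\label{Large}

Here we complete the proof of Theorem \ref{Geometric}. Throughout the section, let $Y \subseteq U_M$ be an invariant subvariety of codimension $j \le 1$.

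We begin with the two groups for which $U_M$, modulo scalars, is open in a projective bundle. If $\cE \subset V \otimes \cO_B$ is a subbundle of rank $k$ over a smooth projective variety $B$, then
\begin{equation} \label{Bundle}
K_{\bP(\cE)} = -kL + K_B - c_1(\cE).
\end{equation}
A section of $\cE(\beta)$, for a divisor $\beta$ on $B$, defines a vertical vector field on $\bP(\cE)$ twisted by $\beta - L$. Suppose that it is not tangent to a given prime divisor, and let $Y'$ be a resolution of that divisor. Contracting top-degree forms with the vector field shows that
\begin{equation} \label{Contract}
K_{Y'} - (K_{\bP(\cE)} + L - \beta)|_{Y'} \quad \text{is effective.}
\end{equation}

\subsection{Lines}

Let $B = \Gr(2,4)$, with Pl\"ucker class $\sigma$, and let $\cE$ be the bundle of cubics vanishing on the line. The quotient $V/\cE$ is the symmetric cube of the dual tautological bundle, so $c_1(\cE) = -6\sigma$. As $K_B = -4\sigma$, we have
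\begin{equation} \label{LineK}
K_{\bP(\cE)} = -16L + 2\sigma.
\end{equation}
The bundle of linear forms vanishing on the line becomes globally generated after twisting by $\sigma$, and hence so does $\cE$. An invariant divisor is not a union of fibres, since $\GL_4$ is transitive on $B$. Thus, if $j=1$ then \eqref{Contract} applies with $\beta = \sigma$. It shows that $K_{Y'} + 15L - \sigma$ is effective, so $a(Y) \le 15$.

\subsection{Tritangent planes}

Let $\tau$ be the hyperplane class on the space of planes $\Pi \subset \bP^3$, and let $\cQ$ be the bundle of linear forms on $\Pi$, so that $c_1(\cQ) = \tau$. Let $B$ be the relative Hilbert scheme of three points on $\bP(\cQ)$. It is a crepant resolution of the relative symmetric cube \cite{Bea1983}. Multiplying three linear forms gives a morphism $B \to \bP(\Sym^3 \cQ)$, and we write $\nu$ for the pullback of $\cO(1)$.

The relative canonical bundle of $\bP(\cQ)$ is $\cO(-3)$ twisted by $-\tau$, and the map from the triple fibre product to the symmetric cube is \'etale in codimension one. Hence $K_B = -3\nu - 7\tau$. Let $\cE$ be the bundle of cubics whose restriction to $\Pi$ is a multiple of the given product. It is an extension of $\cO(-\nu)$ by $\cO(-\tau)^{\oplus 10}$, so \eqref{Bundle} gives
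\[
K_{\bP(\cE)} + 13L = 2(L - \nu) + 3\tau.
\]
The class $L - \nu$ is represented by the divisor on which $F|_\Pi = 0$, which contains no smooth forms. Thus $a(Y) \le 13$ if $j=0$.

Now let $j=1$. Multiplying the equation of $\Pi$ by a fixed quadric gives a section of $\cE(\tau)$. If one of the resulting vector fields is not tangent to $Y$, then $a(Y) \le 12$, by \eqref{Contract}. Otherwise, the closure of $Y$ is a union of fibres over $B$. There are two orbits of triples of distinct coplanar lines, namely triangles and concurrent triples, so $Y$ must be the locus where the lines are concurrent.

Modulo scalars, this locus is birational to $\bP(\cE')$ over the variety of flags $P \in \Pi$, where $\cE'$ is the rank 14 bundle of cubics for which $F|_\Pi$ has a triple point at $P$. Let $\tau'$ be the hyperplane class for $P$. The dual of $V/\cE'$ is $P \otimes \Sym^2 \Pi$, so $c_1(\cE') = -6\tau' - 4\tau$. The flag variety has canonical class $-3\tau' - 3\tau$, whence
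\[
K_{\bP(\cE')} + 14L = 3\tau' + \tau.
\]
Therefore $a(Y) \le 14$.

\subsection{Nanson's vector fields}

The other four groups will be treated together. For $1 \le i \le 4$, the cubic form
\[
\xi_i(F) = \frac{\partial}{\partial x_i} \Hess(F)
\]
has degree four in the coefficients of $F$, where $\Hess(F)$ is the Hessian determinant. We regard $\xi_i$ as a vector field on $V$. The following is essentially due to Nanson \cite{Nan1899}.

\begin{lemma} \label{Nanson}
The vector fields $\xi_i$ are tangent to the hypersurface $\Delta = 0$. If $F$ is smooth, then $\mathfrak{gl}_4 F$ and the four vectors $\xi_i(F)$ span $V$.
\end{lemma}

\begin{proof}
Let $P$ be a singular point of $S_F$, and let $\mathsf H$ be the Hessian matrix. By Euler's identity $\mathsf H(P) P = 0$, so the adjugate of $\mathsf H(P)$ is a multiple of $PP^t$. The value of $\xi_i(F)$ at $P$ is therefore a multiple of
\[
P^t (\partial_i \mathsf H) P = 2 \partial_i F(P) = 0.
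\]
At a general point of the discriminant, the tangent hyperplane consists of the cubics vanishing at the singular point, so the first assertion follows.

The sixteen cubics $x_k \partial_i F$ also vanish at $P$. The determinant of these twenty cubics is thus divisible by $\Delta$, and it has degree 32. For the Fermat cubic they are non-zero multiples of the twenty monomials, so the determinant is a non-zero constant times $\Delta$.
\end{proof}

\begin{lemma} \label{Omega}
There is a volume form $\omega$ on $Y$, homogeneous of degree $4+3j$, such that $\Delta^{1/2} \omega$ is single-valued and the following hold whenever $v(F) = 0$.
\begin{enumerate}
\item We have $A_v(\omega) \ge 0$, and the inequality is strict unless the centre of $v$ on $V$ consists of cones.
\item If $v(\Delta) = 0$ then $A_v(\omega) \ge 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $dF$ for the standard top-degree form on $V$. If $j=0$, put $\eta = dF$. If $j = 1$, then the tangent hyperplane to $Y$ at a general point contains $\mathfrak{gl}_4 F$, so by Lemma \ref{Nanson} some $\xi_i$ is not tangent to $Y$. In this case, let $\eta$ be the contraction of $dF$ with $\xi_i$. Let $\omega$ be the pullback of $\Delta^{-1/2} \eta$ to $Y$. It is non-zero, its degree is $20 + 3j - 16$, and it satisfies (2).

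Let $V' \to V$ be the functorial log resolution of the discriminant, which is an isomorphism over $U$. The local flow of $\xi_i$ preserves the discriminant, so $\xi_i$ lifts to a vector field on $V'$ tangent to every component of the boundary \cite[\S 4]{GKK2010}. Let $z_1, z_2, \ldots$ be local equations for these components. Then $\Delta^{-1/2} dF$ is locally the product of $\prod_k z_k^{a_k}$ and a logarithmic form. By Proposition \ref{Integrable} we have $a_k \ge 0$, with strict inequality unless the component maps into the set of cones.

Contraction with the lift of $\xi_i$ preserves logarithmic forms. Lemma \ref{Pullback} thus gives
\[
A_v(\omega) \ge \sum_k a_k v(z_k).
\]
If $v(\Delta) > 0$ then the centre of $v$ on $V'$ lies on some boundary component, and (1) follows.
\end{proof}

\subsection{Coble's functions}

Let $\tilde V$ be the normalisation of $V$ in $\tilde U$. We recall some classical facts, for which see \cite{Cob1917, Nar1982, CGL2009} and \cite[\S 9.4]{Dol2012}. The local monodromy around the discriminant is a reflection. The complement of $\tilde U$ in $\tilde V$ consists of 36 prime divisors $D_\alpha$, one for each positive root, and the inertia group of $D_\alpha$ is generated by the reflection $s_\alpha$. The function $\Delta^{1/2}$ is defined on $\tilde V$, and has divisor $\sum_\alpha D_\alpha$. For each of the 40 subsystems $\Psi$ of type $3A_2$, write $D_\Psi$ for the sum of its nine divisors $D_\alpha$.

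A marked cubic surface is the blow-up of six points $P_i \in \bP^2$. Let $[ijk]$ be the determinant of $P_i, P_j, P_k$, and let $C$ be the determinant that vanishes when the six points lie on a conic. Coble's forty covariants $\gamma_\Psi$ are, up to sign, the products
\[
[ijk][lmn]C, \qquad [ikl][jkl][kmn][lmn][mij][nij],
\]
where $\{i,j,k,l,m,n\} = \{1,\ldots,6\}$. The group $W$ permutes their ratios up to sign.

A monomial in the $[ijk]$ and $C$ that has degree zero in each point is a unit on $\tilde U$. Its divisor on $\tilde V$ can be read off by substituting $P_i = (1,t_i,t_i^3)$. The positive roots are then
\[
\alpha_{ij} = t_i - t_j, \qquad \alpha_{ijk} = t_i + t_j + t_k, \qquad \alpha_0 = t_1 + \cdots + t_6,
\]
and a monomial which becomes $\pm \prod \alpha^{n_\alpha}$ has divisor $\sum n_\alpha D_\alpha$. With $\delta = \prod \alpha_{ij}$, we have
\begin{equation} \label{Roots}
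[ijk] = \pm \alpha_{ij} \alpha_{ik} \alpha_{jk} \alpha_{ijk}, \qquad C = \pm \delta \alpha_0, \qquad \gamma_\Psi = \pm \delta \prod_{\alpha \in \Psi} \alpha,
\end{equation}
where products are over positive roots.

\begin{lemma} \label{Coble}
There are $\SL_4$-invariant regular functions $\Gamma_\Psi$ and $\Theta$ on $\tilde V$, homogeneous of degree eight, such that
\[
\dv(\Gamma_\Psi) = 2D_\Psi, \qquad \dv(\Theta) = 3D_{\alpha_0} + \sum D_{\alpha_{ij}}.
\]
A power of $\Gamma_\Psi$ is fixed by the stabiliser of $\Psi$, and $\Delta^{-1/2} \Theta$ is fixed by the stabiliser of $\pm \alpha_0$. The function $\Theta$ vanishes above every cone.
\end{lemma}

\begin{proof}
Put $f = \sum_{\Psi'} (\gamma_{\Psi'}/\gamma_\Psi)^2$. The divisor $\dv(f) + 2D_\Psi$ is effective, independent of $\Psi$, and $W$-stable. It contains no $D_\alpha$, because the sum of squares $\sum_{\Psi'} \prod_{\alpha \in \Psi'} \alpha^2$ is positive at a general real point of any root hyperplane. It is therefore the pullback of a divisor on $V$, and is principal. This proves the existence of $\Gamma_\Psi$. By \eqref{Roots}, we may then take
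\[
\Theta = \frac{\Delta^{1/2}}{\Gamma_\Psi} \cdot \frac{C^2 \gamma_\Psi^2}{\prod [ijk]}.
\]

The coordinate ring of $\tilde V$ is a graded domain, finite over $\bC[V]$, so its units are constant. A function with divisor $\sum n_\alpha D_\alpha$ is thus homogeneous and $\SL_4$-invariant, and transforms by a character under the stabiliser in $W$ of its divisor. Taking the norm to $V$ shows that its degree is $\frac{16}{36} \sum n_\alpha$, which is eight in both of our cases.

The stabiliser of $\pm \alpha_0$ is generated by the reflections in $\alpha_0$ and the $\alpha_{ij}$. Each of these fixes pointwise a divisor along which $\Delta^{-1/2}\Theta$ has order zero, and so it fixes this function. Finally, the non-leading coefficients of the characteristic polynomial of $\Theta$ over $\bC[V]$ are $\SL_4$-invariants of positive degree. These vanish on cones, since the $\SL_4$-orbit of a cone has zero in its closure.
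\end{proof}

\subsection{Cancelling the poles}

Let $\omega$ be as in Lemma \ref{Omega}, and let $v(F) = 0$. By Lemma \ref{Dictionary}(2), it suffices to find a homogeneous multiple of $\omega$, of degree at most 15, for which $A_v \ge 1$ for all such $v$. There is nothing to check when $v(\Delta) = 0$, so we assume that $v(\Delta) > 0$.

First let $M$ be the stabiliser of $\pm \alpha_0$. By Lemma \ref{Coble}, the form $\Theta \omega$ is single-valued on $Y$, and has degree $12+3j$. If the centre of $v$ consists of cones then $v(\Theta) > 0$, and otherwise $A_v(\omega) > 0$. In both cases the integer $A_v(\Theta \omega)$ is positive, as required.

For the last three groups, we claim that
\begin{equation} \label{Sixth}
A_v(\Delta^{1/6} \omega) \ge
\begin{cases}
1, & \text{if } v(\Delta) \ge 2 \\
2/3, & \text{if } v(\Delta) = 1.
\end{cases}
\end{equation}
This is clear if $v(\Delta) \ge 6$. By \eqref{Covariance}, each monomial of $\Delta$ has degree at least eight in the coefficients of the terms involving $w$, so $\Delta$ has multiplicity at least eight at every cone. Hence, if $v(\Delta) \le 5$ then $A_v(\omega) > 0$. As $A_v(\omega) + v(\Delta)/2$ is an integer, we then have $A_v(\omega) \ge 1$ when $v(\Delta)$ is even, and $A_v(\omega) \ge 1/2$ when it is odd. This gives \eqref{Sixth}.

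Suppose that $v(\Delta) = 1$. A general point of the centre of $v$ on $\tilde V/M$ then lies over a smooth point of the discriminant. A point of $\tilde V$ above it lies on a unique $D_\alpha$, and has stabiliser $\{1, s_\alpha\}$. If $s_\alpha \notin M$, then $\tilde V \to \tilde V/M$ is \'etale there. In that case $v$ has an unramified extension to a field containing $\Delta^{1/2}$, which is impossible. Therefore $s_\alpha \in M$.

The subgroup of index two contains no reflection. Nor does the normaliser of a group $\langle g \rangle$ of order three with no non-zero fixed vector. Indeed, the element $g$ makes $\bR^6$ into a complex vector space, and an involution in the normaliser is linear or conjugate-linear. The dimension of its $(-1)$-eigenspace is then even or equal to three. For these two groups, therefore, the form $\Delta^{1/6} \omega$ suffices, and $a(Y) \le 28/3 + 3j$.

Finally, let $M$ be the stabiliser of $\Psi$. A reflection cannot interchange two of the three orthogonal planes spanned by the components of $\Psi$, so $s_\alpha \in M$ implies that $\alpha \in \Psi$. If $v(\Delta) = 1$, it follows that $v(\Gamma_\Psi) = 1$. By \eqref{Sixth}, the form $\Gamma_\Psi^{1/3} \Delta^{1/6} \omega$ suffices, and its degree is $12 + 3j$.

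All six groups have now been considered. This proves Theorem \ref{Geometric}, and with it Theorem \ref{Groups}.

\section{Rational lines}
\label{Lines}

It remains to prove Theorem \ref{MainThm}. The height $h(\ell)$ of a rational line is the Euclidean norm of a primitive Pl\"ucker vector $p \in \bZ^6$ for it.

\subsection{A factorisation of the discriminant}

Let
\[
I = \{ (F,\ell) \in V \times \Gr(2,4): F|_\ell = 0 \},
\]
and let $I^+$ be the variety of pairs $(F,p)$, where $p$ is any non-zero Pl\"ucker vector of a line on which $F$ vanishes. By \eqref{LineK}, the Jacobian of the generically finite map $I \to V$ is an $\SL_4$-invariant function $J(F,p)$ on $I^+$, of bidegree $(4,2)$.

For the line $z=w=0$, write $F = zQ_1(x,y) + wQ_2(x,y) + \cdots$. Moving the line infinitesimally changes $F|_\ell$ by $l_1Q_1 + l_2Q_2$, with $l_1$ and $l_2$ linear. Hence $J$ is the resultant of $Q_1$ and $Q_2$, up to a constant. It is irreducible, and vanishes exactly when $S_F$ is singular at a point $P \in \ell$. The differential of $\Delta$ at such an $F$ is a multiple of evaluation at $P$, so it kills all cubics vanishing on $\ell$. Therefore
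\[
\Delta = J^2 \rho,
\]
where $\rho(F,p)$ is regular and $\SL_4$-invariant on $I^+$, of bidegree $(24,-4)$.

Rescale $J$ so that $\rho$ has integer coefficients when $p$ is the primitive vector of the line $z=w=0$. The group $\SL_4(\bZ)$ is transitive on primitive Pl\"ucker vectors, and $\mathrm{SO}_4(\bR)$ is transitive on real ones of unit length. Thus, for integral $F$ and primitive $p$, we have
\begin{equation} \label{RhoSize}
\rho(F,p) \in \bZ, \qquad \rho(F,p) \ll |F|^{24} h(\ell)^{-4}.
\end{equation}

Proposition \ref{Integrable} says that $A_v(\Delta^{-1/2} dF) \ge 0$ for every valuation with a centre on $V$. Since $dF/J$ locally generates the canonical bundle of $I$, it follows that the pair $(I, \frac12 \dv(\rho))$ is log canonical. The same then holds on the projectivisation $\bP(\cE)$ of $I$.

\subsection{Lines of large height}

\begin{prop} \label{LargeHeight}
Fix $\kappa > 0$. There are $O(H^{15+\eps})$ pairs $(F,\ell) \in I(\bQ)$ such that $F$ is smooth and integral, $|F| \le H$, and $h(\ell) \ge \kappa H$.
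\end{prop}

\begin{proof}
Let $\bx$ be the tuple consisting of $\rho$ and the twentieth powers of the coefficients of $F$. It defines a generically finite map $I^+ \to \bA^{21}$. We shall verify \eqref{Hyp}, with $\theta = 3/4$, for the single-valued form
\[
\omega = \frac{p_{12}}{J} \, dF \wedge \frac{d\rho}{\rho}.
\]

Given a valuation $v$, choose a coefficient $f$ of $F$ and a coordinate $t$ of $p$ with $v(f) = v(F)$ and $v(t) = v(p)$. Near the centre of $v$ on $\bP(\cE)$, we can write
\[
\rho = f^{24} t^{-4} \rho_0, \qquad
\omega = \frac{p_{12}}{t} \cdot \frac{f^{16}}{t} \cdot \eta \wedge \frac{df}f \wedge \frac{dt}t,
\]
where $\rho_0$ is a local equation for $\dv(\rho)$ and $\eta$ generates the canonical bundle of $\bP(\cE)$. The product of a log canonical pair with two copies of $(\bP^1, 0 + \infty)$ is log canonical, so
\[
A_v \Bigl( \eta \wedge \frac{df}f \wedge \frac{dt}t \Bigr) \ge \frac{v(\rho_0)}2.
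\]
As $4v(t) = 24v(F) + v(\rho_0) - v(\rho)$, we obtain
\begin{equation} \label{Key}
A_v(\omega) \ge 10 v(F) + \frac{v(\rho)}4 + \frac{v(\rho_0)}4 \ge \frac34 v(\bx).
\end{equation}
Now suppose that $v(\bx) \ge 0$. If one of the three terms in the middle of \eqref{Key} is positive, then so is the integer $A_v(\omega)$. If all three vanish, then $v(f) = v(t) = 0$, and $A_v(\omega) \ge 1$ by Lemma \ref{Pullback}. This confirms \eqref{Hyp}.

Let $Z^+ \subset I^+$ be the closed subset provided by Proposition \ref{Count}, with $\eps/20$ in place of $\eps$. Outside a proper closed subset $Z \subset I$, the fibres of $Z^+ \to I$ have fewer than $n$ points, for some fixed $n$. Consider a pair $(F,\ell) \notin Z$ as in the statement, with primitive Pl\"ucker vector $p$. There is a positive integer $m \le n$ for which $(F,p/m) \notin Z^+$. By \eqref{RhoSize}, the tuple $\bx$ is integral and $O(H^{20})$ at this point. Hence there are $O(H^{15+\eps})$ such pairs, and $Z$ does not depend on $\kappa$.

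To finish, we repeat the argument of \S \ref{Smallest}, with $M$ the stabiliser of a line, so that $U_M$ is open in $I$. This time, call a closed subset admissible if the asserted bound holds outside it for every fixed $\kappa > 0$. A non-singular integer matrix changes both $|F|$ and $h(\ell)$ by bounded factors, so the components of the smallest admissible set are again invariant. We have just seen that this set is not the whole of $U_M$. Theorem \ref{Geometric} therefore applies to each component, and as before the set is empty.
\end{proof}

\subsection{Lines of small height}

Let $\ell$ be a rational line of height $h \le H$. Its integer points form a lattice of rank two and determinant $h$. The orthogonal complement of the primitive lattice $\Lambda_\ell$ is, up to bounded index, the symmetric cube of this lattice. Hence
\[
\det \Lambda_\ell \asymp h^6, \qquad c_\ell \asymp h^{-6}.
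\]
There are $O(T^4)$ lines of height at most $T$, by \cite{Sch1968}. Consequently
\begin{equation} \label{Sums}
\sum_\ell h(\ell)^{-5} < \infty, \qquad \sum_{h(\ell) > H} c_\ell \ll H^{-2},
\end{equation}
and in particular $c$ is finite.

The integral linear forms vanishing on $\ell$ have a basis of vectors of length $O(h)$. Their products with quadratic monomials generate $\Lambda_\ell$. A reduced basis $b_1, \ldots, b_{16}$ of $\Lambda_\ell$ therefore has $|b_i| \ll h$, and comparing lattice points with volumes gives
\[
\# \{ F \in \Lambda_\ell: |F| \le H \} = c_\ell H^{16} + O(H^{15} h^{-5}).
\]
In this basis, the coordinates of such an $F$ are $O(H/|b_i|)$. The discriminant does not vanish identically on $\Lambda_\ell$, so the number of singular forms among them is at most a constant times
\[
\frac hH \prod_{i \le 16} \frac H{|b_i|} \ll H^{15} h^{-5}.
\]
Summing over $\ell$ using \eqref{Sums}, and adding the contribution from Proposition \ref{LargeHeight}, we find that there are
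\[
cH^{16} + O(H^{15+\eps})
\]
pairs consisting of a smooth form with $|F| \le H$ and a rational line on $S_F$.

It remains to pass from pairs to forms. If $S_F$ contains two rational lines that meet, then they span a rational tritangent plane. If it contains two skew rational lines, then the difference of their classes is a root fixed by $G_F$. By Theorem \ref{Groups} there are $O(H^{15+\eps})$ such forms, and each occurs in at most 27 pairs. This gives the formula for $R(H)$.

Finally, if $G_F \ne W$ and $S_F$ contains no rational line, then $G_F$ lies in a maximal subgroup that is not the stabiliser of a line. Theorem \ref{Groups} thus yields
\[
0 \le E(H) - R(H) \ll H^{15+\eps},
\]
and the proof of Theorem \ref{MainThm} is complete.

\end{document}
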